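# Maximum likelihood for Gibbs point processes is asymptotically normal and efficient at almost every parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study exponential families of Gibbs point processes and random fields with finite-range many-body interactions and pair tails of order $|u|^{-2d}$. These include the Strauss, hard-core and area-interaction models, and the Lennard-Jones model in dimensions 2 and 3. We prove that the border-corrected maximum likelihood estimator is asymptotically normal and efficient at every parameter where the pressure has bounded second difference quotients, hence at Lebesgue-almost every parameter. This holds for every ergodic Gibbs measure, with no assumption of mixing, uniqueness, high temperature or low activity. The key step is a dichotomy valid at every parameter: given the boundary condition, the fluctuations of a sufficient statistic on the square-root-of-volume scale are either Gaussian or infinite. We also show that normality can fail on the exceptional set.

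## 1. Introduction

The maximum pseudolikelihood estimator of a Gibbs model is asymptotically normal irrespective of phase transitions. This was proved for finite-range models in [GK, JK, CJ, BCD]. Coeurjolly and Lavancier [CL] extended it to pair potentials decaying like $|u|^{-\gamma}$ with $\gamma>2d$. Pseudolikelihood is a substitute for the likelihood, which is believed to be more efficient, but much less is known about the maximum likelihood estimator (MLE).

* Dereudre and Lavancier [DL] proved consistency in great generality, without a rate.
* Asymptotic normality was proved by Mase [M92] for very sparse processes and by Jensen [Je] in the Dobrushin uniqueness region. Lattice counterparts are in [M84, Ja]. Recent central limit theorems for Gibbs functionals [HOS] assume a non-percolation condition that implies uniqueness.
* Beyond weak dependence, the limit law was known for special models, such as the planar Ising model [Pi] and the Curie–Weiss model [CG].

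Finding the asymptotic distribution of the MLE for general Gibbs models is called "a challenging open question" in [DL]; see also [D, §3.1]. For the exponential families of Section 2 we prove the following.

1. At almost every parameter the model is locally asymptotically normal, the MLE is normal and efficient, and the usual Wald and likelihood-ratio confidence regions are valid (Theorem 1 and Corollary 2).
2. At every parameter, conditional fluctuations are Gaussian or infinite. When they are Gaussian, the MLE behaves like a Gaussian vector projected onto a convex set (Theorem 3).
3. This projection can be nontrivial, so the exceptional set cannot be removed (Proposition 4).

The idea is as follows. Let $I$ be the largest variance of a limit point of a normalized sufficient statistic, given the boundary condition. Tile a large cube with blocks at a scale where this variance is nearly attained. The tiling yields an integration by parts formula, which says that every limit point has location Fisher information at most $1/I$. Equality then holds in the Cramér–Rao inequality, which forces the limit to be Gaussian. A separate entropy argument, using the pressure, controls the normalizing constants.

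We borrow the use of conditional centering within Stein's method from [Bo, GK, JK, CJ]. Characterizing the Gaussian by its Fisher information is familiar from information-theoretic central limit theorems [Ba, Jo].

## 2. Setting and results

### 2.1 The models

Let $(\mathbb X,\pi)$ be a standard Borel probability space with a point $o$ such that $\pi(\{o\})>0$. Let $N:\mathbb X\to[0,\infty)$ be measurable with $N(o)=0$. A configuration is an element $x\in\mathbb X^{\mathbb Z^d}$. For a point process, $x_i$ is the pattern in the cell $i+[0,1)^d$, $\pi$ is the Poisson law, and $o$ is the empty pattern.

We use the supremum norm on $\mathbb Z^d$, and put $\Lambda_n=\{1,\dots,n\}^d$ and $(\tau_ix)_j=x_{i+j}$. The configuration $x_A$ equals $x$ on $A$ and $o$ elsewhere, and $\varnothing$ equals $o$ everywhere. Elements of $\mathbb X^A$ are extended by $o$. Juxtaposition joins configurations on disjoint sets.

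Fix an integer $R\ge1$, and call the translates of $\{0,\dots,R\}^d$ *patches*. The model is given by three measurable ingredients.

* A function $u(x)\in\mathbb R^{1+q}$ depending only on the sites in $\{0,\dots,R\}^d$, with $u(\varnothing)=0$.
* A hard core $\chi(x)=\prod_i c(\tau_ix)$. Here $c(x)\in\{0,1\}$ depends on the same sites, $c(\varnothing)=1$, and $c(x_A)\ge c(x)$ for all $A$. One may take $c\equiv1$.
* Pair terms $v_k(a,b)=v_{-k}(b,a)\in\mathbb R^{1+q}$, vanishing for $|k|\le R$, with
$$|v_k(a,b)|\le J_kN(a)N(b),\qquad J_k=J_{-k}\le C|k|^{-2d}.$$

Put $\eta_i(x)=\sum_{j\ne i}|i-j|^{-2d}N(x_j)$ and $\Omega=\{x:\chi(x)=1,\ \eta_0(x)<\infty\}$. For finite $\Lambda$ and $x\in\Omega$, define $V_\Lambda=(T^0_\Lambda,T_\Lambda)\in\mathbb R\times\mathbb R^q$ by
$$V_\Lambda(x)=\sum_i\big[u(\tau_ix)-u(\tau_i(x_{\Lambda^c}))\big]+\sum_{\{i,j\}\cap\Lambda\neq\emptyset}v_{j-i}(x_i,x_j).$$
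Then
$$V_\Lambda(x)=V_B(x)+V_\Lambda(x_{B^c})\qquad(B\subset\Lambda).\tag{1}$$

For $\vartheta$ in an open convex set $\Theta\subset\mathbb R^q$, let $U^\vartheta_\Lambda=T^0_\Lambda+\vartheta\cdot T_\Lambda$. This is minus the energy. The Gibbs kernel and the conditional log-likelihood are
$$\mu^\vartheta_{\Lambda,x}(d\xi)=\frac{\chi(\xi x_{\Lambda^c})\,e^{U^\vartheta_\Lambda(\xi x_{\Lambda^c})}}{Z^\vartheta_\Lambda(x)}\,\pi^\Lambda(d\xi),\qquad \mathcal L_\Lambda(\vartheta;x)=U^\vartheta_\Lambda(x)-\log Z^\vartheta_\Lambda(x).$$

We make three assumptions. In the first two, the constants $a,C>0$ may depend on $\vartheta\in\Theta$ but not on $\Lambda$ or $x\in\Omega$.

**(A1) Stability.** $\displaystyle\int\chi(\xi)\exp\Big(U^\vartheta_\Lambda(\xi)+a\sum_{i\in\Lambda}N(\xi_i)^2\Big)\pi^\Lambda(d\xi)\le e^{C|\Lambda|}$.

**(A2) Lower regularity.** $\displaystyle U^\vartheta_\Lambda(x)-U^\vartheta_\Lambda(x_\Lambda)\le C\sum_{i\in\Lambda}N(x_i)\,\eta_i(x_{\Lambda^c})$.

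**(A3) Identifiability.** For each $h\ne0$ there is a finite $A$ with $\pi^A\{\xi:\chi(\xi)=1,\ h\cdot T_A(\xi)\neq0\}>0$.

A compact subset of $\Theta$ lies in the convex hull of finitely many points of $\Theta$. By Hölder's inequality and linearity, the constants in (A1) and (A2) are therefore locally uniform in $\vartheta$.

**Examples.** Condition (A3) only says that the parametrization is not redundant. Conditions (A1) and (A2) hold in the following cases.

* *Pair potentials* $\sum_m\vartheta_mg_m$, together with a log-activity parameter, that are superstable and bounded below and have $g_m(u)=O(|u|^{-2d})$ at infinity. Take $N$ to be the number of points. This covers the Strauss model and, by [R], the potentials of [CL] with $\gamma\ge2d$. In particular it covers the 12–6 Lennard-Jones potential for $d\le3$. The case $d=3$ is outside the central limit theorem of [CL].
* *Finite-range models* in which $u$ is a bounded function plus a linear function of the number of points in one cell. Take $N=\mathbf 1_{\{a\ne o\}}$. This covers hard spheres, the area-interaction model and Geyer's saturation model.
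* *Finite-state lattice fields* with bounded finite-range potentials, with the same $N$.

Let $\mathcal G(\theta)$ be the set of $\mathbb Z^d$-invariant laws $P$ of an $\Omega$-valued $X$ such that $\mathbb EN(X_0)^2<\infty$ and, for all finite $\Lambda$, the conditional law of $X_\Lambda$ given $X_{\Lambda^c}$ is $\mu^\theta_{\Lambda,X}$. In the first example the moment condition holds for all tempered Gibbs measures [R]. In the others it is trivial.

The pressure is
$$p(\vartheta)=\limsup_n n^{-d}\log Z^\vartheta_{\Lambda_n}(\varnothing).$$
It is finite and convex on $\Theta$. Call $\theta$ **regular** if
$$p(\theta+t)+p(\theta-t)-2p(\theta)=O(|t|^2)\qquad(t\to0).$$
Every point near which $p$ is $C^2$ is regular. By Alexandrov's theorem, a convex function has a second-order Taylor expansion almost everywhere. Hence **Lebesgue-almost every $\theta\in\Theta$ is regular.**

### 2.2 The estimator

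We observe $X$ only on $W_n=\{i:\operatorname{dist}(i,\Lambda_n)\le r_n\}$, where $R\le r_n\le\infty$ and
$$n^d\sum_{|k|>r_n}J_k\to0\qquad\text{or}\qquad\liminf r_n/n>0.\tag{2}$$
For finite range one can take $r_n=R$, which is the usual minus sampling. For tails $|k|^{-\gamma}$ with $\gamma>2d$ one can take $r_n=n^\alpha$ with $d/(\gamma-d)<\alpha<1$. In both cases $|W_n|\sim n^d$. For $\gamma=2d$ one can take $r_n=\delta n$ with any $\delta>0$.

The log-likelihood is $\mathcal L_n(\vartheta)=\mathcal L_{\Lambda_n}(\vartheta;X_{W_n})$. The MLE $\hat\theta_n$ is its maximizer over $\Theta$. Every limit statement about $\hat\theta_n$ includes the assertion that this maximizer exists and is unique with probability tending to one. With $\theta$ the true parameter, put
$$L_n(h)=\mathcal L_n(\theta+n^{-d/2}h)-\mathcal L_n(\theta),\qquad \hat I_n=-n^{-d}\nabla^2\mathcal L_n(\hat\theta_n).$$
We also write
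$$\mathcal F_A=\sigma(X_i:i\in A),\quad \mathcal B_n=\mathcal F_{\Lambda_n^c},\quad \mathbb E_B=\mathbb E[\,\cdot\mid\mathcal F_{B^c}],$$
$$S_B=T_B(X)-\mathbb E_BT_B(X),\qquad Y_n=n^{-d/2}T_{\Lambda_n}(X).$$
Symmetric matrices are identified with quadratic forms: $I(h)=h^\top Ih$.

### 2.3 Results

**Theorem 1.** *Let $\theta$ be regular and let $P\in\mathcal G(\theta)$ be ergodic. There are a positive definite matrix $I=I(\theta,P)$ and random vectors $\Delta_n\Rightarrow\mathcal N(0,I)$, not depending on $(r_n)$, such that:*

*(a) $L_n(h)=h\cdot\Delta_n-\frac12I(h)+o_P(1)$, locally uniformly in $h$.*

*(b) $n^{d/2}(\hat\theta_n-\theta)=I^{-1}\Delta_n+o_P(1)\Rightarrow\mathcal N(0,I^{-1})$.*

*(c) $\hat I_n\to I$ in probability. If $p$ has a second-order Taylor expansion at $\theta$, then $I\le\nabla^2p(\theta)$.*

*Moreover, for every $P\in\mathcal G(\theta)$, ergodic or not,*
$$n^{d/2}\hat I_n^{1/2}(\hat\theta_n-\theta)\Rightarrow\mathcal N(0,\mathrm{Id}),\qquad 2\big(\mathcal L_n(\hat\theta_n)-\mathcal L_n(\theta)\big)\Rightarrow\chi^2_q.\tag{3}$$

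Let $P_{n,h}$ be the law obtained from $P$ by keeping $X_{\Lambda_n^c}$ and resampling $X_{\Lambda_n}$ with parameter $\theta+n^{-d/2}h$. Call an estimator $\tilde\theta_n$ *locally equivariant* if $n^{d/2}(\tilde\theta_n-\theta)-h$ has a limit law under $P_{n,h}$ that does not depend on $h$.

**Corollary 2 (efficiency).** *Let $\theta$ be regular and let $P\in\mathcal G(\theta)$ be ergodic.*

*(a) The MLE is locally equivariant. The limit law of any locally equivariant estimator is the convolution of $\mathcal N(0,I^{-1})$ with a probability measure.*

*(b) Let $B$ be finite, and let $f\in L^2(P;\mathbb R^q)$ satisfy $\mathbb E_Bf=0$ and $\mathbb E|f||S_B|<\infty$. Suppose that $\mathsf U=\mathbb E[fS_B^\top]$ is invertible and that $n^{-d}\operatorname{Var}\big(\sum_{B+i\subset\Lambda_n}f\circ\tau_i\big)\to\Sigma$. Then $\mathsf U^{-1}\Sigma\,\mathsf U^{-\top}\ge I^{-1}$.*

The matrix in (b) is the sandwich covariance of the estimating function $f$. By the conditional Georgii–Nguyen–Zessin formula [CL], the pseudolikelihood, logistic and Takacs–Fiksel scores have this form with $B=\{0\}$. So none of these methods has a smaller asymptotic covariance than the MLE.

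**Theorem 3.** *Let $\theta\in\Theta$ be arbitrary and let $P\in\mathcal G(\theta)$ be ergodic. There are a subspace $F\subset\mathbb R^q$ and a positive definite quadratic form $I$ on $F$ with the following properties.*

*(a) The orthogonal projection of $Y_n$ on $F$ equals $b_n+\Delta_n+o_P(1)$. Here $b_n$ is $\mathcal B_n$-measurable, and the conditional law of $\Delta_n$ given $\mathcal B_n$ converges weakly in probability to $\mathcal N(0,I)$.*

*(b) If $h\notin F$, then $|h\cdot Y_n-c_n|\to\infty$ in probability for all $\mathcal B_n$-measurable $c_n$, and $L_n(h)\to-\infty$ in probability. If $q=1$ and $F=\{0\}$, then $n^{d/2}(\hat\theta_n-\theta)\to0$ in probability.*

*(c) If $F=\mathbb R^q$, there are $\mathcal B_n$-measurable closed convex sets $\Gamma_n\ni0$ such that*
$$n^{d/2}(\hat\theta_n-\theta)=\operatorname*{argmax}_{h\in\Gamma_n}\big(h\cdot\Delta_n-\tfrac12I(h)\big)+o_P(1).$$

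For one-parameter families this covers every case: the rescaled MLE either tends to zero or is asymptotically a Gaussian variable clipped to an interval.

**Proposition 4.** *Consider the planar Ising model at a known, sufficiently low temperature, with the external field as parameter. Let $\theta=0$ and let $P$ be the plus phase. There are constants $I,c\in(0,\infty)$ and $\mathcal B_n$-measurable $a_n\in[-c,0]$ such that*
$$n\hat\theta_n=\max(a_n,\Delta_n/I)+o_P(1),\qquad\Delta_n\Rightarrow\mathcal N(0,I).$$
*In particular, no subsequence of $n\hat\theta_n$ has a Gaussian limit.*

**What is not covered.** We do not treat tails with $d<\gamma<2d$, irregular parameters such as an interaction radius, or the likelihood with free boundary conditions. For $q\ge2$ we do not determine the law of the MLE at the exceptional parameters where $F\ne\mathbb R^q$. Corollary 2(a) concerns the experiment in which the law of the boundary condition is held fixed.

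## 3. Two estimates

From now on $\theta$ and an ergodic $P\in\mathcal G(\theta)$ are fixed, and we omit the superscript $\theta$. The parameter $\vartheta$ ranges over a compact subset of $\Theta$. Constants $C$ may depend on this subset, on the model and on $P$. We write $N_i$ for the function $\xi\mapsto N(\xi_i)$.

Let $\mu$ and $\nu=z^{-1}e^w\mu$ be probability measures, with $w$ integrable under both. Put $\|\mu-\nu\|=\sup_A|\mu(A)-\nu(A)|$. Then
$$\mu(w)\le\log z\le\nu(w),\tag{4}$$
$$\|\mu-\nu\|\le\mu(|w|\wedge1)+\nu(|w|\wedge1),\tag{5}$$
$$\nu(A)\log\frac1{\mu(A)}\le\log2+\nu(w)-\mu(w).\tag{6}$$
Here (4) is Jensen's inequality. For (5), if $z\le1$ then $\|\mu-\nu\|=\mu((1-e^w/z)_+)\le\mu(|w|\wedge1)$; otherwise exchange $\mu$ and $\nu$. Finally, (6) is the entropy inequality, since $\mathrm{KL}(\nu\|\mu)=\nu(w)-\log z\le\nu(w)-\mu(w)$.

Call an $\Omega$-valued random configuration $\tilde X$ *tame* if $\sup_j\mathbb EN(\tilde X_j)^2\le\mathbb EN(X_0)^2$. For example, $X_A$ is tame for every $A$.

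**Lemma 5.** *For tame $\tilde X$ and finite $\Lambda$,*
$$\mathbb E|\log Z^\vartheta_\Lambda(\tilde X)|+\mathbb E\int\Big(\sum_{i\in\Lambda}N(\xi_i)^2+|T_\Lambda(\xi\tilde X_{\Lambda^c})|\Big)\mu^\vartheta_{\Lambda,\tilde X}(d\xi)\le C|\Lambda|.$$

*Proof.* Put $\Xi(x)=\sum_{i\in\Lambda}(1+\eta_i(x)^2)$. By (A1), (A2) and the inequality $CN_i\eta_i\le\frac a2N_i^2+C'\eta_i^2$,
$$Z^\vartheta_\Lambda(x)\,\mu^\vartheta_{\Lambda,x}\big(e^{\frac a2\sum N_i^2}\big)\le e^{C\,\Xi(x)}.$$
The empty configuration gives $Z^\vartheta_\Lambda(x)\ge\pi(\{o\})^{|\Lambda|}$. Hence $|\log Z^\vartheta_\Lambda|\le C\,\Xi$, and Jensen's inequality gives $\mu^\vartheta_{\Lambda,x}(\sum N_i^2)\le C\,\Xi$.

For a coordinate vector $e$ and a small fixed $\varepsilon>0$,
$$\mu^\vartheta_{\Lambda,x}\big(e^{\varepsilon|e\cdot T_\Lambda|}\big)\le\big(Z_\Lambda^{\vartheta+\varepsilon e}+Z_\Lambda^{\vartheta-\varepsilon e}\big)/Z_\Lambda^\vartheta\le2e^{C\,\Xi}.$$
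So $\mu^\vartheta_{\Lambda,x}(|T_\Lambda|)\le C\,\Xi$. Finally, $\mathbb E\,\Xi(\tilde X)\le C|\Lambda|$ by Minkowski's inequality. ∎

The next lemma controls the effect of changing the configuration far from $\Lambda$. Part (b) is needed only for the borderline decay $|k|^{-2d}$.

**Lemma 6.** *Let $\Lambda$ be finite and $\operatorname{dist}(\Lambda,A)>R$. Let $\tilde X$ be tame and equal to $X$ outside $A$. Put*
$$w(\xi)=V_\Lambda(\xi\tilde X_{\Lambda^c})-V_\Lambda(\xi X_{\Lambda^c}),\qquad \epsilon(\Lambda,A)=|\Lambda|\max_{i\in\Lambda}\sum_{j\in A}J_{j-i}.$$

*(a) Each of the following has expectation at most $C\epsilon(\Lambda,A)$:*
$$|w(X_\Lambda)|,\quad\mu^\vartheta_{\Lambda,X}(|w|),\quad\mu^\vartheta_{\Lambda,\tilde X}(|w|),\quad\|\mu^\vartheta_{\Lambda,X}-\mu^\vartheta_{\Lambda,\tilde X}\|,\quad|\mathcal L_\Lambda(\vartheta;X)-\mathcal L_\Lambda(\vartheta;\tilde X)|.$$

*(b) Let $\Lambda=\Lambda_n$, and let $A$ and $\tilde X$ depend on $n$, with $\operatorname{dist}(\Lambda_n,A)\ge\delta n$ for a fixed $\delta>0$. Then $\epsilon(\Lambda_n,A)\le C_\delta$ and $\mathbb E\|\mu_{\Lambda_n,X}-\mu_{\Lambda_n,\tilde X}\|\to0$.*

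*Proof.* (a) No patch meets both $\Lambda$ and $A$. So the two kernels have the same hard core, and only pair terms contribute to $w$. Thus $w(\xi)=\sum_{i\in\Lambda}\phi_i(\xi_i)$, where
$$|\phi_i|\le\rho_iN,\qquad\rho_i=\sum_{j\in A}J_{j-i}\big(N(X_j)+N(\tilde X_j)\big),\qquad\|\rho_i\|_{2}\le C\epsilon(\Lambda,A)/|\Lambda|.$$
The first three bounds follow from the Cauchy–Schwarz inequality and Lemma 5. The last two then follow from (5) and (4).

(b) The bound on $\epsilon$ follows from $\sum_{|k|\ge\delta n}J_k\le C_\delta n^{-d}$. Write $\mu=\mu_{\Lambda,X}$ and $\nu=\mu_{\Lambda,\tilde X}$. Let $\beta_{ij}$ be the total variation distance between the law of $(\xi_i,\xi_j)$ under $\mu$ and the product of its marginals. We first show that
$$n^{-2d}\sum_{i,j\in\Lambda}\mathbb E\beta_{ij}\to0.\tag{7}$$

Let $g(a,X)$ be the $\pi$-density of $\mu_{\{0\},X}$, viewed as an element of $L^1(\pi\otimes P)$. For $H\not\ni0$, let $g_H$ be its conditional expectation given $a$ and $\mathcal F_H$. This is the conditional density of $X_0$ given $\mathcal F_H$. With $H_r=\{k:|k|>r\}$, backward martingale convergence gives
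$$\alpha_r:=\sup_{r'\ge r}\|g_{H_r}-g_{H_{r'}}\|_1\to0.$$
If $H_{r'}\subset H\subset H_r$, conditioning gives $\|g_H-g_{H_{r'}}\|_1\le\alpha_r$. Therefore, when $i$ is at distance more than $r$ from $\Lambda^c\cup\{j\}$, stationarity gives
$$\mathbb E\beta_{ij}=\tfrac12\big\|g_{(\Lambda^c\cup\{j\})-i}-g_{\Lambda^c-i}\big\|_1\le\alpha_r.$$
For fixed $r$ this covers all but $o(n^{2d})$ pairs, which proves (7).

Now replace $w$ by the scalar $(1,\theta)\cdot w$, so that $\nu\propto e^w\mu$. The variable $\rho=\max_i\rho_i$ satisfies
$$\mathbb E\rho\le C\sum_{j\in A}\operatorname{dist}(j,\Lambda)^{-2d}\le C_\delta n^{-d}.$$
Split each $\phi_i$ according to whether $N\le M$, and bound the first part by its variance. This gives
$$\mu(|w-\mu(w)|)\le Cn^d\rho\Big[M\Big(n^{-2d}\sum_{i,j}\beta_{ij}\Big)^{1/2}+n^{-d}\sum_i\mu(N_i\mathbf 1_{N_i>M})\Big].$$
The second term in the bracket has expectation $\mathbb E[N(X_0)\mathbf 1_{N(X_0)>M}]$. Letting $n\to\infty$ and then $M\to\infty$ shows that $\mu(|w-\mu(w)|)\to0$ in probability.

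For $\varepsilon>0$ put $E=\{|w-\mu(w)|>\varepsilon\}$. Then $\mu(E)\to0$ in probability. By (a), $\nu(w)-\mu(w)=O_P(1)$, so (6) gives $\nu(E)\to0$ in probability. Applying (5) to $w-\mu(w)$ yields $\|\mu-\nu\|\le2\varepsilon+\mu(E)+\nu(E)$, and (b) follows. ∎

## 4. Fluctuations are Gaussian or infinite

Fix $h\neq0$ and put $y_n=h\cdot Y_n$. Resample $X$ inside $\Lambda_n$ from $\mu_{\Lambda_n,X}$. A prime on a variable with index $n$ denotes its value at the resampled configuration. Given $\mathcal B_n$, the two configurations are independent and identically distributed. Define
$$D_n=y_n-y_n',\qquad I=I(h)=\sup_{M>0}\ \limsup_{n\to\infty}\ \tfrac12\mathbb E[D_n^2\wedge M^2]\in[0,\infty].$$

Let $\mathcal T_n$ be the set of $\mathcal B_n$-measurable random $C^2$ functions $\varphi:\mathbb R\to\mathbb C$ with $|\varphi|,|\dot\varphi|,|\ddot\varphi|\le1$, where dots denote derivatives. A *Stein sequence* is a sequence of real $G_n\in L^2(P)$ with $\mathbb E[G_n\mid\mathcal B_n]=0$ and
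$$\sup_{\varphi\in\mathcal T_n}\big|\mathbb E[G_n\varphi(y_n)]-\mathbb E\dot\varphi(y_n)\big|\to0.\tag{8}$$
For a fixed $\varphi\in C_b^2$, applying (8) to $y\mapsto\mathbb E[\varphi(y-y_n')\mid\mathcal B_n]$ gives
$$\mathbb E[G_n\varphi(D_n)]=\mathbb E\dot\varphi(D_n)+o(1).\tag{9}$$

**Lemma 7.** *Let $B$ be finite and $\sigma=h\cdot S_B$. Let $f\in L^2(P)$ satisfy $\mathbb E_Bf=0$ and $\mathbb E|f\sigma|<\infty$. Put $G^f_n=n^{-d/2}\sum_{B+i\subset\Lambda_n}f\circ\tau_i$. Then*
$$\sup_{\varphi\in\mathcal T_n}\big|\mathbb E[G_n^f\varphi(y_n)]-\mathbb E[f\sigma]\,\mathbb E\dot\varphi(y_n)\big|\to0.$$

*Proof.* Write $f_i=f\circ\tau_i$ and $\sigma_i=\sigma\circ\tau_i$. By (1), $\varphi(y_n-n^{-d/2}\sigma_i)$ is $\mathcal F_{(B+i)^c}$-measurable, so it is orthogonal to $f_i$. Also,
$$|\varphi(y)-\varphi(y-t)-t\dot\varphi(y)|\le2|t|(1\wedge|t|).$$
Summing over $i$, we get
$$\Big|\mathbb E[G^f_n\varphi(y_n)]-\mathbb E\Big[\dot\varphi(y_n)\,n^{-d}\sum_if_i\sigma_i\Big]\Big|\le2\,\mathbb E\big[|f\sigma|(1\wedge n^{-d/2}|\sigma|)\big]\to0.$$
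By the mean ergodic theorem, $n^{-d}\sum_if_i\sigma_i\to\mathbb E[f\sigma]$ in $L^1$. ∎

The next lemma is the central step.

**Lemma 8.** *We have $I>0$, and there is a Stein sequence with $\limsup_n\mathbb EG_n^2\le1/I$, where $1/\infty=0$.*

*Proof.* **Step 1: a test function on one block.** Fix $M,\delta>0$ and an integer $\ell$ with $\delta\ell>R$. Put $B=\Lambda_\ell$ and $s=\ell+\lceil\delta\ell\rceil$. Let $\psi(t)=\max(-M,\min(t,M))$, and define
$$f(x)=\int\psi\Big(\ell^{-d/2}h\cdot\big[T_B(x)-T_B(\xi x_{B^c})\big]\Big)\mu_{B,x}(d\xi),\qquad \kappa_\ell=\tfrac12\mathbb E[D_\ell^2\wedge M^2].$$
Thus $f=\mathbb E[\psi(D_\ell)\mid X]$. Let $f'$ be the value of $f$ after resampling $B$. Exchanging the two configurations changes the sign of $\psi(D_\ell)$. Hence $\mathbb E_Bf=0$ and
$$\mathbb Ef^2=\tfrac12\mathbb E[\psi(D_\ell)(f-f')]\le\tfrac12\sqrt{2\kappa_\ell}\,\sqrt{2\,\mathbb Ef^2}.$$
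Using the same symmetry once more, we obtain
$$\mathbb Ef^2\le\kappa_\ell,\qquad\lambda:=\mathbb E[f\,h\cdot S_B]=\tfrac12\ell^{d/2}\,\mathbb E[\psi(D_\ell)D_\ell]\ge\ell^{d/2}\kappa_\ell.\tag{10}$$

**Step 2: separated blocks are almost orthogonal.** We claim that
$$e_\ell:=\sum_{k\in\mathbb Z^d\setminus\{0\}}\big|\mathbb E[f\cdot f\circ\tau_{sk}]\big|\quad\text{is finite and tends to }0\text{ as }\ell\to\infty.\tag{11}$$
Let $\tilde X$ be $X$ with the block $B+sk$ resampled. It has law $P$ and is conditionally independent of $X$ given $\mathcal F_{(B+sk)^c}$. Hence $\mathbb E[f(\tilde X)f(\tau_{sk}X)]=0$, and the $k$-th term of (11) is at most $M\,\mathbb E|f(X)-f(\tilde X)|$.

In the notation of Lemma 6,
$$|f(X)-f(\tilde X)|\le2M\|\mu_{B,X}-\mu_{B,\tilde X}\|+\ell^{-d/2}|h|\big(|w(X_B)|+\mu_{B,X}(|w|)\big).$$
Since $\operatorname{dist}(B,B+sk)\ge\delta\ell|k|$, we have $\epsilon(B,B+sk)\le C_\delta|k|^{-2d}$. By Lemma 6(a), the $k$-th term is $O(|k|^{-2d})$ uniformly in $\ell$. By Lemma 6(a) and (b), it tends to $0$ for each fixed $k$. Dominated convergence proves (11).

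**Step 3: summing the translates.** Split the sum defining $G_n^f$ into its $s^d$ residue classes modulo $s$. Each class has at most $(n/s+1)^d$ terms, so its sum has second moment at most $(n/s+1)^d(\kappa_\ell+e_\ell)$. The triangle inequality in $L^2$ gives
$$\limsup_n\mathbb E(G_n^f)^2\le s^d(\kappa_\ell+e_\ell).$$
If $\kappa_\ell>0$, Lemma 7 and (10) show that $G_n=G_n^f/\lambda$ is a Stein sequence with
$$\limsup_n\mathbb EG_n^2\le\Big(\frac s\ell\Big)^d\,\frac{\kappa_\ell+e_\ell}{\kappa_\ell^2}.\tag{12}$$

**Step 4: positivity.** Suppose that $\kappa_\ell=0$ for infinitely many $\ell$. By stationarity there are cubes $\Lambda\uparrow\mathbb Z^d$ such that, almost surely, $h\cdot T_\Lambda(\xi X_{\Lambda^c})$ is constant for $\mu_{\Lambda,X}$-almost all $\xi$. The constant is $0$, because the empty configuration is an atom.

Take $A$ as in (A3), and consider $\xi\in\mathbb X^A$ with $\chi(\xi)=1$. For large $\Lambda$ we have $\chi(\xi X_{\Lambda^c})=1$. Also $T_\Lambda(\xi X_{\Lambda^c})\to T_A(\xi)$, since the $\eta_i(X)$ are finite. As $\pi(\{o\})>0$, it follows that $h\cdot T_A(\xi)=0$ for $\pi^A$-almost every such $\xi$. This contradicts (A3).

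So $\kappa_\ell>0$ for large $\ell$, and an $L^2$-bounded Stein sequence exists. If $I=0$, then $D_n\to0$ in probability, and (9) with $\varphi=\sin$ gives $0=1$. Hence $I>0$.

**Step 5: the sharp constant.** Let $0<a<I$. Choose $M$ such that $\kappa_\ell>a$ for infinitely many $\ell$. Along these $\ell$, the right side of (12) has upper limit at most $(1+\delta)^d/a$. Since $a$ and $\delta$ are arbitrary, for each $j\ge1$ there is a Stein sequence $G_n^{(j)}$ with
$$\limsup_n\mathbb E(G_n^{(j)})^2\le1/I+1/j.$$
Take $G_n=G_n^{(j(n))}$ with $j(n)\to\infty$ slowly enough. ∎

**Proposition 9.** *(a) If $I=\infty$, then $|D_n|\to\infty$ and $|y_n-c_n|\to\infty$ in probability, for all $\mathcal B_n$-measurable $c_n$.*

*(b) If $I<\infty$, then $D_n$ is tight and $y_n=b_n^h+\Delta_n^h+o_P(1)$. Here $b_n^h$ is $\mathcal B_n$-measurable, $\Delta^h_n$ is bounded in $L^2$, $\mathbb E[\Delta_n^h\mid\mathcal B_n]=0$, and*
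$$\mathbb E[e^{\mathrm it\Delta^h_n}\mid\mathcal B_n]\to e^{-It^2/2}\quad\text{in }L^1,\text{ for every }t\in\mathbb R.$$

*Proof.* Let $G_n$ be given by Lemma 8.

(a) Here $G_n\to0$ in $L^2$. Applying (8) to $\arctan(\cdot-c_n)$ gives $\mathbb E[(1+(y_n-c_n)^2)^{-1}]\to0$. The same argument with (9) handles $D_n$.

(b) By the definition of $I$,
$$\limsup_nP(|D_n|>M)\le2I/M^2,$$
so $D_n$ is tight. Put $\Delta_n=IG_n$, omitting the superscript $h$. Then $\limsup\mathbb E\Delta_n^2\le I$.

Choose an odd function $\varphi_M\in C_b^2$ with $0\le\dot\varphi_M\le1$ and $\varphi_M(t)=t$ on $[-M,M]$. The definition of $I$ gives $\limsup\mathbb E\varphi_M(D_n)^2\le2I$. By symmetry and (9),
$$\begin{aligned}\mathbb E\big(\varphi_M(D_n)-(\Delta_n-\Delta_n')\big)^2&=\mathbb E\varphi_M(D_n)^2-4\,\mathbb E[\Delta_n\varphi_M(D_n)]+2\,\mathbb E\Delta_n^2\\&\le2I-4I\,P(|D_n|\le M)+2I+o(1)\\&\le8I^2/M^2+o(1).\end{aligned}$$
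Letting $M\to\infty$ shows that $(y_n-\Delta_n)-(y_n'-\Delta_n')\to0$ in probability.

Let $b_n$ be a conditional median of $y_n-\Delta_n$ given $\mathcal B_n$. For i.i.d. variables $W,W'$ one has $P(|W-\operatorname{med}W|>\varepsilon)\le2P(|W-W'|>\varepsilon)$. Applied conditionally, this gives $y_n-b_n-\Delta_n\to0$ in probability.

Now let $A_n$ be complex and $\mathcal B_n$-measurable with $|A_n|\le1$. Put $\Phi_n(t)=\mathbb E[A_ne^{\mathrm it\Delta_n}]$. The $L^2$ bound on $\Delta_n$ and (8) give, locally uniformly in $t$,
$$\dot\Phi_n(t)=\mathrm i\,\mathbb E\big[\Delta_nA_ne^{\mathrm it(y_n-b_n)}\big]+o(1)=-It\,\Phi_n(t)+o(1).$$
Hence $\Phi_n(t)-e^{-It^2/2}\,\mathbb EA_n\to0$. Since the $A_n$ are arbitrary, this is the asserted $L^1$ convergence. ∎

## 5. The pressure controls the likelihood

Define the mean conditional relative entropy
$$\mathcal K_\Lambda(t)=\mathbb E\,\mathrm{KL}\big(\mu^\theta_{\Lambda,X}\,\|\,\mu_{\Lambda,X}^{\theta+t}\big)=\mathbb E\big[\mathcal L_\Lambda(\theta;X)-\mathcal L_\Lambda(\theta+t;X)\big].$$
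It is finite by Lemma 5. It increases with $\Lambda$, by the chain rule for relative entropy and the consistency of the kernels. The point of the next bound is that it has no error term of surface order.

**Lemma 10.** *There is a limit point $m$ of $n^{-d}\mathbb ET_{\Lambda_n}(X)$ such that*
$$\mathfrak d(t):=p(\theta+t)-p(\theta)-t\cdot m\ge0$$
*and the following holds. For $\delta>0$, $\delta\ell>R$, $s=\ell+\lceil\delta\ell\rceil$, and all $t$ in a fixed small ball about $0$,*
$$\mathcal K_{\Lambda_\ell}(t)\le s^d\,\mathfrak d(t)+C_\delta.\tag{13}$$

*Proof.* **Step 1: large cubes.** Let $\Lambda=\Lambda_n$, and let $\Lambda^-$ be the concentric cube of side $n-2R$. Put $\omega(\xi)=\sum_{i\in\Lambda}N(\xi_i)\eta_i(X_{\Lambda^c})$. We have
$$\sum_{i\in\Lambda}\mathbb E\eta_i(X_{\Lambda^c})^2\le C\sum_{i\in\Lambda}\operatorname{dist}(i,\Lambda^c)^{-2d}=o(n^d).$$
By Lemma 5 and the Cauchy–Schwarz inequality, both $\mathbb E\mu^\vartheta_{\Lambda,X}(\omega)$ and $\mathbb E\mu^\vartheta_{\Lambda^-,\varnothing}(\omega)$ are $o(n^d)$.

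Since $\chi(\xi)\ge\chi(\xi X_{\Lambda^c})$, (A2) and Jensen's inequality give
$$\log Z^\vartheta_\Lambda(\varnothing)\ge\log Z_\Lambda^\vartheta(X)-C\mu^\vartheta_{\Lambda,X}(\omega).$$
Conversely, restrict the integral defining $Z^\vartheta_\Lambda(X)$ to configurations that are empty outside $\Lambda^-$. These interact with $X_{\Lambda^c}$ only through pair terms, so Jensen's inequality gives
$$\log Z^\vartheta_\Lambda(X)\ge\log Z^\vartheta_{\Lambda^-}(\varnothing)-Cn^{d-1}-C\mu^\vartheta_{\Lambda^-,\varnothing}(\omega).$$
Therefore $\limsup_n n^{-d}\mathbb E\log Z_{\Lambda_n}^\vartheta(X)=p(\vartheta)$ for every $\vartheta$.

Choose a subsequence attaining this upper limit for $\vartheta=\theta$. By Lemma 5 we may assume that $n^{-d}\mathbb ET_{\Lambda_n}(X)$ converges along it, to some $m$. Then
$$0\le\liminf_nn^{-d}\mathcal K_{\Lambda_n}(t)\le\mathfrak d(t).\tag{14}$$

**Step 2: superadditivity.** Let $B_1,\dots,B_{k_n}$ be the blocks $\Lambda_\ell+sk$, $k\in\mathbb Z^d$, contained in $\Lambda_n$, and let $A$ be their union. Then $k_n\sim(n/s)^d$. No patch meets two blocks, so
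$$\mu^\vartheta_{A,X}=z^{-1}e^w\bigotimes_j\mu^\vartheta_{B_j,X_{A^c}},$$
where $w$ collects the pair terms between different blocks. These pairs are at distance at least $\delta\ell$. Using $2N_iN_j\le N_i^2+N_j^2$, we get
$$|w|\le C_\delta\,\ell^{-d}\sum_{i\in A}N_i^2.$$
By (4) and Lemma 5,
$$\mathbb E\Big|\mathcal L_A(\vartheta;X)-\sum_j\mathcal L_{B_j}(\vartheta;X_{B_j\cup A^c})\Big|=\mathbb E|w(X_A)-\log z|\le C_\delta k_n.$$
By Lemma 6, replacing $X_{B_j\cup A^c}$ by $X$ changes the $j$-th term by at most $C_\delta$ in $L^1$. Applying this with $\vartheta=\theta$ and $\vartheta=\theta+t$, and using stationarity, we find
$$\mathcal K_{\Lambda_n}(t)\ge\mathcal K_A(t)\ge k_n\big(\mathcal K_{\Lambda_\ell}(t)-C_\delta\big).$$
Divide by $n^d$ and apply (14). ∎

## 6. Proofs of the main results

Let $L_n^\infty$ denote $L_n$ for $r_n=\infty$, so that $e^{L_n^\infty(h)}=dP_{n,h}/dP$. Put $\tilde Y_n=n^{-d/2}T_{\Lambda_n}(X_{W_n})$. By (2) and Lemma 6 with $\tilde X=X_{W_n}$,
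$$\tilde Y_n-Y_n=o_P(1),\qquad\mathbb E\|\mu_{\Lambda_n,X}-\mu_{\Lambda_n,X_{W_n}}\|\to0,\qquad L_n(h)-L_n^\infty(h)=O_P(1).\tag{15}$$

### Proof of Theorem 3

**(a)** Let $F=\{h:I(h)<\infty\}$, with $I(0)=0$. By Proposition 9, $F$ is the set of $h$ for which $h\cdot(Y_n-Y_n')$ is tight, so it is a subspace. For an orthonormal basis $(e_j)$ of $F$, put
$$\Delta_n=\sum_j\Delta_n^{e_j}e_j,\qquad b_n=\sum_jb_n^{e_j}e_j.$$
This gives the stated decomposition.

For nonzero $h\in F$, the variable $H_n=h\cdot\Delta_n-\Delta_n^h$ is conditionally centered and bounded in $L^2$, and $H_n-H_n'\to0$ in probability. Hence $\mathbb E|H_n|\le\mathbb E|H_n-H_n'|\to0$. It follows that
$$\mathbb E[e^{\mathrm ih\cdot\Delta_n}\mid\mathcal B_n]\to e^{-I(h)/2}\quad\text{in }L^1,\qquad h\in F.$$
The sequence $\Delta_n$ is tight, and any limit point $\Delta$ satisfies $h\cdot\Delta\sim\mathcal N(0,I(h))$. So $I$ is a quadratic form on $F$, positive definite by Lemma 8. Lévy's continuity theorem, applied along subsequences, gives the convergence of the conditional laws.

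**(b)** The first assertion is Proposition 9(a). Since $L_n(h)-h\cdot\tilde Y_n$ is $\mathcal B_n$-measurable, (15) gives $|L_n(h)|\to\infty$ in probability. As a function of the configuration in $\Lambda_n$, $e^{L_n(h)}$ has integral one under $\mu_{\Lambda_n,X_{W_n}}$. By (15), $P(L_n(h)>t)\le e^{-t}+o(1)$. Thus $L_n(h)\to-\infty$.

If $q=1$ and $F=\{0\}$, then for each $\varepsilon>0$ we have $L_n(\pm\varepsilon)<0=L_n(0)$ with probability tending to one. A one-parameter exponential log-likelihood is either affine or strictly concave. So on this event $L_n$ has a unique maximizer, and it lies in $(-\varepsilon,\varepsilon)$.

**(c)** Let $\nu_n$ be the image of $\mu_{\Lambda_n,X_{W_n}}$ under the map
$$\xi\mapsto n^{-d/2}T_{\Lambda_n}(\xi X_{W_n\setminus\Lambda_n})-b_n.$$
It is $\mathcal B_n$-measurable. By (a) and (15), it converges weakly in probability to $\mathcal N(0,I)$. By definition,
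$$L_n(h)=h\cdot(\tilde Y_n-b_n)-K_n(h),\qquad K_n(h)=\log\int e^{h\cdot y}\nu_n(dy),\tag{16}$$
and $\tilde Y_n-b_n=\Delta_n+o_P(1)$. With probability tending to one, $\nu_n$ is not carried by a hyperplane, so $L_n$ is strictly concave.

Choose $M_n\to\infty$ so slowly that $\int_{|y|\le M_n}e^{h\cdot y}\nu_n(dy)\to e^{I(h)/2}$ in probability, locally uniformly in $h$. Put
$$\zeta_n(h)=\int_{|y|>M_n}e^{h\cdot y}\nu_n(dy),\qquad\Gamma_n=\{h:\zeta_n(h)\le1\}.$$
The set $\Gamma_n$ is convex, contains $0$, and is closed by Fatou's lemma. Locally uniformly in $h$,
$$L_n(h)=h\cdot\Delta_n-\log\big(e^{I(h)/2}+\zeta_n(h)\big)+o_P(1).\tag{17}$$
Also $\zeta_n(0)=o_P(1)$, and Hölder's inequality gives
$$\zeta_n(th)\le\zeta_n(0)^{1-t}\zeta_n(h)^t\qquad(0<t<1).\tag{18}$$

Let $Q_n(h)=h\cdot\Delta_n-\frac12I(h)$, and let $h_n^*$ maximize $Q_n$ on $\Gamma_n$. Since $Q_n(h_n^*)\ge0$, we have $h_n^*=O_P(1)$. Let $\bar h_n$ maximize $L_n$ on the ball $\{|h|\le|h_n^*|+1\}$. This ball lies in $n^{d/2}(\Theta-\theta)$ with probability tending to one.

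Since $L_n(\bar h_n)\ge0$, (17) gives $\zeta_n(\bar h_n)=O_P(1)$. Fix $t\in(0,1)$. By (18), $t\bar h_n\in\Gamma_n$ with probability tending to one, and $\zeta_n(th_n^*)=o_P(1)$. Hence, by (17),
$$Q_n(\bar h_n)\ge L_n(\bar h_n)-o_P(1)\ge L_n(th_n^*)-o_P(1)=Q_n(th_n^*)-o_P(1).$$
Because $h_n^*$ maximizes the quadratic $Q_n$ on the convex set $\Gamma_n$, we get
$$\tfrac12I(t\bar h_n-h_n^*)\le Q_n(h_n^*)-Q_n(t\bar h_n)\le(1-t)\,O_P(1)+o_P(1),$$
where the $O_P(1)$ term does not depend on $t$. Letting $t\uparrow1$ gives $\bar h_n-h_n^*=o_P(1)$.

So $\bar h_n$ is interior to the ball with probability tending to one. By strict concavity it is then the unique global maximizer $n^{d/2}(\hat\theta_n-\theta)$. ∎

### Proof of Theorem 1

Since $\mathfrak d\ge0$, regularity gives $\mathfrak d(t)\le\mathfrak d(t)+\mathfrak d(-t)=O(|t|^2)$. By (13) with $\ell=n$, for every $h$,
$$-\mathbb EL_n^\infty(h)=\mathcal K_{\Lambda_n}(n^{-d/2}h)=O(1).$$
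Also $\mathbb E(L_n^\infty(h))_+\le\mathbb Ee^{L_n^\infty(h)}=1$. Thus $L_n^\infty(h)$ is bounded in $L^1$, and $L_n(h)=O_P(1)$ by (15).

Theorem 3(b) now forces $F=\mathbb R^q$, and (16) gives $K_n(h)=O_P(1)$ for every $h$. Consequently $\int e^{c|y|}\nu_n(dy)=O_P(1)$ for every $c$. Combined with the weak convergence of $\nu_n$, this shows that $K_n$ and its first two derivatives converge to those of $\frac12I(\cdot)$, locally uniformly in probability. By (16), this proves (a).

By (18), $\zeta_n(h)\le\zeta_n(0)^{1/2}e^{K_n(2h)/2}=o_P(1)$ for every $h$. So the convex set $\Gamma_n$ contains any given ball with probability tending to one. Theorem 3(c) then gives (b).

Next, $\hat I_n=\nabla^2K_n\big(n^{d/2}(\hat\theta_n-\theta)\big)\to I$ in probability. For the bound in (c), write
$$\mathcal K_{\Lambda_n}(n^{-d/2}h)=\mathbb E\big[e^{L_n^\infty(h)}-1-L_n^\infty(h)\big].$$
The integrand is nonnegative. Fatou's lemma, part (a) and (13) give
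$$\tfrac12I(h)\le\tfrac12(1+\delta)^d\,h^\top\nabla^2p(\theta)h+C_\delta.$$
Replace $h$ by $th$ and divide by $t^2$. Letting $t\to\infty$ and then $\delta\to0$ proves (c).

For ergodic $P$, (3) follows from (a)–(c). For general $P\in\mathcal G(\theta)$, invariant events agree almost surely with tail events, so almost every ergodic component of $P$ belongs to $\mathcal G(\theta)$ [Ge, Ch. 14]. The limits in (3) do not depend on the component, and dominated convergence finishes the proof. ∎

### Proof of Corollary 2

(a) Theorem 1(a) with $r_n=\infty$ says that $(P_{n,h})$ is locally asymptotically normal with nonsingular information $I$. For such a family, Hájek's convolution theorem [H] states that the limit law of every locally equivariant estimator has $\mathcal N(0,I^{-1})$ as a convolution factor. By Le Cam's third lemma, $\Delta_n\Rightarrow\mathcal N(Ih,I)$ under $P_{n,h}$. Contiguity and Theorem 1(b) then show that the MLE is locally equivariant.

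(b) Let $a,h\in\mathbb R^q$. Apply Lemma 7 to $a\cdot f$ and the test function $\varphi_M(\,\cdot-h\cdot b_n)$. With $\Delta\sim\mathcal N(0,I)$, the Cauchy–Schwarz inequality gives in the limit
$$|a^\top\mathsf Uh|\;\mathbb E\dot\varphi_M(h\cdot\Delta)\le(a^\top\Sigma a)^{1/2}\big(\mathbb E\varphi_M(h\cdot\Delta)^2\big)^{1/2}.$$
Letting $M\to\infty$ yields $(a^\top\mathsf Uh)^2\le(a^\top\Sigma a)\,I(h)$. The choice $h=I^{-1}\mathsf U^\top a$ gives $\mathsf UI^{-1}\mathsf U^\top\le\Sigma$, which is the claim. ∎

### Proof of Proposition 4

Take $\mathbb X=\{\pm1\}$, $o=+1$ and $T_\Lambda(x)=\sum_{i\in\Lambda}(x_i-1)$. Let $m^*>0$ be the spontaneous magnetization, so that $m=m^*-1$ in Lemma 10. We use three classical facts.

1. The one-sided derivatives of $p$ at $0$ are $\dot p(0\pm)=\pm m^*-1$.
2. At low temperature, $p$ has finite one-sided derivatives of all orders at $0$ [ML].
3. $|\log Z^\vartheta_{\Lambda_n}(x)-n^2p(\vartheta)|\le C_0n$ for all $x$ and $\vartheta$. This follows by tiling a large square with copies of $\Lambda_n$ and cutting the bonds between them.

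By facts 1 and 2, $\mathfrak d(t)=O(t^2)$ as $t\downarrow0$. The proof of Theorem 1 therefore applies to every $h>0$. It gives $F=\mathbb R$ and $\zeta_n(h)=o_P(1)$. So the right endpoint of the interval $\Gamma_n$ tends to $+\infty$ in probability.

For $c>0$, convexity gives $p(-c/n)-p(0)\ge(c/n)(m^*+1)$. By the ergodic theorem, $T_{\Lambda_n}(X)=n^2(m^*-1)+o_P(n^2)$. With fact 3,
$$L_n(-c)\le-cn(m^*-1)-cn(m^*+1)+2C_0n+o_P(n)=-2n(cm^*-C_0)+o_P(n).$$
Fix $c>C_0/m^*$. Then $L_n(-c)\to-\infty$, and (17) gives $\zeta_n(-c)\to\infty$ in probability. So the left endpoint of $\Gamma_n$ lies in $[-c,0]$ with probability tending to one. Theorem 3(c) gives the expansion, with $a_n=\max(-c,\inf\Gamma_n)$.

Every limit law of $n\hat\theta_n$ is carried by $[-c,\infty)$ and agrees with $\mathcal N(0,1/I)$ on $(0,\infty)$. Such a law is not Gaussian. ∎
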